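\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{algo}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Optimal communication cost of simulating local measurements on entangled states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reproducing the outcomes of local measurements on an entangled state by classical means requires communication. Two bits suffice for the correlation of two-outcome measurements in any dimension, but the cost of the whole joint distribution was left open by Regev and Toner. In this paper, we determine its order, uniformly over the dimension. With $m_A$ and $m_B$ outcomes and total variation error $\eps$, the cost is $\Theta(m_Am_B/\eps^2)$ bits in the worst case and $\Theta(m_Am_B/\eps)$ bits on average. We also show that exact simulation of two-outcome measurements in dimension $d$ costs $\Theta(d)$ bits on average. The lower bounds allow shared randomness and arbitrary interaction. For approximate simulation, they rest on a latent Gaussian representation of discrete labels attached to a random basis. For exact simulation, they rest on a heat flow on the rotation group.
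\end{abstract}

\textbf{keywords} Bell nonlocality; Communication complexity; Gleason's theorem; Invariance principle; Latent Gaussian variables.

\section{Introduction}
Communication is a natural unit for measuring nonlocality \citep{Mau92,BCT99}. Alice and Bob know a state on $\mathbb{C}^d\otimes\mathbb{C}^d$, and each receives the description of a measurement with $m$ outcomes. They must produce outcomes with the quantum joint distribution, exactly or with error $\eps$, while exchanging few classical bits. \citet{RT09} listed the complexity of this task as an open problem, including the case $m=2$. Three lines of work give partial answers.

\medskip
The \emph{simulation of correlations} only asks for the expectation of the product of two $\pm1$ outcomes. \citet{RT09} achieve it exactly with two bits, whatever the dimension. However, their outcomes have uniform margins, so the joint distribution is in general not reproduced.

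\medskip
The \emph{exact simulation} of the joint distribution is possible with $O(d\log d)$ bits on average \citep{MBCC01}, even with one-way communication \citep{CSB26}. Recently, \citet{GSV26} proved that no message of bounded length suffices when $d\geq4$, already with two outcomes. This does not determine how the average cost grows with $d$. The bound $\Omega(d)$ of \citet{BCT99} uses $d$ outcomes, and the bounds of \citet{CTTKL26} for parallel games also use a growing number of outcomes. With few outcomes, the question is related to the gap between classical and quantum chromatic numbers, for which we refer to \citet{CM26}.

\medskip
The \emph{approximate simulation} has a cost which is bounded independently of $d$. The protocol of \citet{SZ08} uses $O(m^6\eps^{-2}\log(m/\eps))$ bits, and \citet{DKLR11} extend this type of result to non-signaling distributions. However, to our knowledge, the optimal dependence was known neither in $m$ nor in $\eps$.

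\medskip
Lower bounds are difficult because a protocol may compute arbitrary functions of a measurement. Much more is known when the inputs are \emph{correlated Gaussian vectors} \citep{CR12,HLPS19}. It is therefore useful to find measurements which every protocol treats as Gaussian inputs.

\medskip
In this paper, we prove that the dimension-free cost is $\Theta(m^2/\eps^2)$ in the worst case and $\Theta(m^2/\eps)$ on average. The hard measurements are obtained by attaching correlated \emph{discrete labels} to the vectors of a random basis. A quantitative form of Gleason's theorem shows that no label has a large influence on a protocol, so the labels can be replaced by Gaussian vectors with the same covariance. A cell of the contingency table of the labels can vanish while this covariance stays far from singular. Near such a cell the quantum probability is linear, whereas the probabilities produced by a short protocol are almost log-convex. A comparison near a zero of the quantum probability also drives the proof of \citet{GSV26} in fixed dimension. By a separate argument, we prove that exact simulation with two outcomes costs $\Theta(d)$ bits on average.

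\medskip
Section~\ref{model} defines the costs and states the two theorems. Section~\ref{upper} describes the protocols. Section~\ref{lower} deduces the lower bounds from three propositions, which are proved in the appendices. Section~\ref{conclusion} discusses what remains open.

\section{Simulation of local measurements}\label{model}
\subsection{Communication model}
Let $\sigma$ be a density matrix on $\mathbb{C}^d\otimes\mathbb{C}^d$, known to both parties. Alice receives a measurement $A=(A_0,\ldots,A_{m_A-1})$, that is, positive semidefinite matrices which sum to $I$. Bob receives a measurement $B=(B_0,\ldots,B_{m_B-1})$. The target distribution is
\[
p(a,b)=\tr\big(\sigma(A_a\otimes B_b)\big),
\]
and its margins are denoted by $p_A$ and $p_B$. A protocol may use shared and private randomness and any number of rounds. At the end, Alice outputs $a$ and Bob outputs $b$. The protocol has error $\eps$ if, for all $(A,B)$, the law of $(a,b)$ is within total variation distance $\eps$ of $p$. All maps are assumed measurable.

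We denote by $\W_d(\eps)$ the infimum of the numbers $N$ such that every state has a protocol of error $\eps$ which never uses more than $N$ bits. The mean cost $\M_d(\eps)$ is defined in the same way, but only the expected number of bits has to be at most $N$, for every input. Both costs depend on $(m_A,m_B)$. Their suprema over $d$ are denoted by $\W(\eps)$ and $\M(\eps)$. By Markov's inequality, interrupting a protocol of mean cost $N$ after $\lfloor N/\eps\rfloor$ bits adds at most $\eps$ to its error. Thus,
\begin{equation}
\W(2\eps)\leq \M(\eps)/\eps. \label{markov}
\end{equation}

Apart from \eqref{markov}, the lower bounds only use the standard product structure of protocols. Once the shared randomness is fixed, there are at most $2^N$ complete transcripts of length at most $N$. Moreover, the probability of transcript $\omega$ with outputs $(a,b)$ has the form
\begin{equation}
f_{\omega,a}(A)\,g_{\omega,b}(B),\qquad 0\leq f_{\omega,a},\,g_{\omega,b}\leq1. \label{product}
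\end{equation}

\subsection{Optimal costs}
\begin{theorem}[Approximate simulation]\label{main1}
There is an absolute constant $c>0$ such that, for all $m_A,m_B\geq2$ and $0<\eps\leq10^{-5}$,
\[
c\,\frac{m_Am_B}{\eps}\leq \M(\eps)\leq 3\,\frac{m_Am_B}{\eps}
\quad\text{and}\quad
c\,\frac{m_Am_B}{\eps^2}\leq \W(\eps)\leq 12\,\frac{m_Am_B}{\eps^2}.
\]
\end{theorem}

\begin{theorem}[Exact simulation]\label{main2}
There are absolute constants $c>0$ and $d_0$ such that, for all $m_A,m_B\geq2$, $d\geq d_0$ and $0\leq\eps\leq2^{-d}$,
\[
c\,d\leq \M_d(\eps)\leq(5d+1)(\log_2m_B+6).
\]
In particular, $\M_d(0)=\Theta(d)$ for two-outcome measurements.
\end{theorem}

\begin{rem}[Hard instances]
Both lower bounds are proved for the maximally entangled state and real projective measurements. In this case,
\begin{equation}
p(a,b)=\tr(A_aB_b)/d. \label{trace}
\end{equation}
\end{rem}

\section{Simulation protocols}\label{upper}
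\subsection{Approximate simulation}
We use Theorem~1.1 of \citet{RT09}: if Alice and Bob hold real unit vectors $v$ and $w$, then shared randomness and two bits allow them to produce one sign each, whose product has mean $\langle v,w\rangle$. With two more bits, both know this product.

For outcomes of positive probability, consider
\[
v_a=\frac{(A_a\otimes I)\sigma^{1/2}}{\sqrt{p_A(a)}},\qquad
w_b=\frac{(I\otimes B_b)\sigma^{1/2}}{\sqrt{p_B(b)}},
\]
with the inner product $\operatorname{Re}\tr(v^*w)$. These vectors have norm at most one, since $A_a^2\preceq A_a$ and $B_b^2\preceq B_b$. One additional coordinate for each party turns them into unit vectors with the same inner product,
\[
\theta_{ab}=p(a,b)/\sqrt{p_A(a)p_B(b)}\in[0,1].
\]
So, four bits produce a common sign of mean $\theta_{ab}$. The next algorithm combines these signs with two classical sampling devices, the gambler's ruin walk (see \citealp{Hub15}) and the Bernoulli race \citep{DHKN17}.

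\begin{algo}[The rejection sampler]\label{sampler}
Let $m=\sqrt{m_Am_B}$ and $h=\lceil m/(2\eps)\rceil$. Repeat the following trial, with fresh randomness, until it succeeds.
\begin{enumerate}
\item Alice privately draws $a$ with probability proportional to $\sqrt{p_A(a)}$, and Bob privately draws $b$ with probability proportional to $\sqrt{p_B(b)}$.
\item They generate a walk $S_n$, with $S_0=0$ and independent $\pm1$ steps of mean $\theta_{ab}$, until the first time $T\geq1$ at which $S_T\leq0$ or $S_T=h$.
\item If $S_T=h$, the trial succeeds and they output $(a,b)$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of the upper bounds of Theorem~\ref{main1}]
Consider steps of mean $\theta\in(0,1)$ and let $\kappa=(1+\theta)/(1-\theta)$. By the gambler's ruin formula, the walk ends at $h$ with probability
\[
\alpha(\theta)=\frac{1+\theta}{2}\cdot\frac{1-\kappa^{-1}}{1-\kappa^{-h}}=\theta+\frac{\theta}{\kappa^h-1}.
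\]
Since $\kappa^h\geq1+2h\theta$, we have $\theta\leq\alpha(\theta)\leq\theta+1/(2h)$. Wald's identity gives $\theta\,\E T=h\alpha(\theta)-(1-\theta)/2$, so $\E T\leq h+1/2$. Both estimates extend to $\theta\in\{0,1\}$ by continuity.

Let $Z=\sum_{a,b}\sqrt{p_A(a)p_B(b)}$, which is at most $m$. A trial succeeds with output $(a,b)$ with probability $(p(a,b)+e(a,b))/Z$, where $e\geq0$ and $\sum e\leq Z/(2h)\leq\eps$. The final law $(p+e)/(1+\sum e)$ is therefore within $\eps$ of $p$. The mean number of trials is at most $m$. By Wald's identity again, the mean cost is at most
\[
4m(h+1/2)\leq2m^2/\eps+6m\leq3m^2/\eps.
\]
The bound on $\W(\eps)$ follows from \eqref{markov}.
\end{proof}

\subsection{Exact simulation}
The upper bound of Theorem~\ref{main2} is a simple variant of the successive approximation protocol of \citet{MBCC01}. We include it for completeness.

Alice draws $a$ from $p_A$. She then draws a unit vector $\psi$ from the spectral decomposition of Bob's state conditioned on $a$. Bob draws a uniform variable $\zeta\in[0,1]$. It is enough for him to locate $\zeta$ among the thresholds $c_b(\psi)=\langle\psi,(B_0+\cdots+B_b)\psi\rangle$, $0\leq b\leq m_B-2$.

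The unit ball of $\mathbb{C}^d$ has a $1/2$-net with at most $5^{2d}\leq2^{5d}$ points. Starting from $\psi_0=0$, Alice can thus use $5d$ bits in round $j$ to describe a vector $\psi_j$ with $\|\psi-\psi_j\|\leq2^{-j}$. Then $|c_b(\psi)-c_b(\psi_j)|\leq3\cdot2^{-j}$. Bob answers with one bit, and stops the protocol when $\zeta$ is farther than $3\cdot2^{-j}$ from every $c_b(\psi_j)$. His output is then exact. The mean number of rounds is at most $\sum_{j\geq0}\min(1,6m_B2^{-j})\leq\log_2m_B+6$.

\section{Lower bounds}\label{lower}
\subsection{Latent label model}
Let $r=m_A-1$ and $s=m_B-1$. Let $\pi$ be a probability table on $\{0,\ldots,r\}\times\{0,\ldots,s\}$ with positive margins $\mu$ and $\nu$. We generate a pair of measurements in three steps.
\begin{itemize}
\item \emph{Basis}: $U=(u_1,\ldots,u_d)$ is Haar distributed on $O(d)$.
\item \emph{Labels}: $(x_1,y_1),\ldots,(x_d,y_d)$ are drawn from $\pi$, independently of each other and of $U$.
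\item \emph{Measurements}: $A_a=\sum_{i:x_i=a}u_iu_i^\top$ and $B_b=\sum_{i:y_i=b}u_iu_i^\top$.
\end{itemize}
We write $A=A(U,x)$ and $B=B(U,y)$, and we denote the expectation by $\E_\pi$. By \eqref{trace}, the target $p$ is the empirical table of the labels, so $\E_\pi p=\pi$. If the basis were public, the parties could read the labels of a common random index without any communication. However, they only observe $A$ and $B$.

\subsection{Gaussian representation}
Let $\chi=(\chi_1,\ldots,\chi_r)$ and $\chi'=(\chi'_1,\ldots,\chi'_s)$ be orthonormal bases of the centred functions of $L^2(\mu)$ and $L^2(\nu)$, and let
\[
R(\pi)=\E_\pi\big[\chi(x_1)\chi'(y_1)^\top\big].
\]
This matrix is affine in $\pi$, and its operator norm $\|R(\pi)\|$ is the maximal correlation of $\pi$. For a matrix $R$ with $\|R\|\leq1$, we put
\[
\Gamma_{f,g}(R)=\E[f(X)g(Y)],
\]
where $(X,Y)$ is jointly Gaussian, $X$ and $Y$ are standard, and $\E[XY^\top]=R$.

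\begin{prop}[Gaussian representation]\label{gauss}
Fix $\mu$, $\nu$ and $\delta\in(0,1)$. The following holds for all large enough $d$. For any $[0,1]$-valued functions $f$ and $g$ of a measurement, there are functions $\tilde f_U:\R^{dr}\to[0,1]$ and $\tilde g_U:\R^{ds}\to[0,1]$, depending measurably on $U$, such that
\[
\Big|\E_\pi[f(A)g(B)]-\E_U\,\Gamma_{\tilde f_U,\tilde g_U}\big(I_d\otimes R(\pi)\big)\Big|\leq\delta
\]
simultaneously for all tables $\pi$ with margins $\mu,\nu$ and $\|R(\pi)\|\leq1/2$.
\end{prop}

The proof is in Appendix~\ref{appA}. On the Gaussian side, we use the following inequality, proved in Appendix~\ref{appB}. It is a geometric-mean analogue of the correlation inequality of \citet{CR12}, which compares the arithmetic mean at two opposite correlations with the independent case.

\begin{prop}[Three-point inequality]\label{three}
If $f$ and $g$ take values in $[0,1]$, if $\|R\pm D\|\leq1/2$ and if $\|D\|\leq\eta$, then $\Gamma=\Gamma_{f,g}$ satisfies
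\[
\sqrt{\Gamma(R-D)\,\Gamma(R+D)}\geq\Gamma(R)^{\cosh(\sqrt8\,\eta)}.
\]
\end{prop}

Suppose that $0<\eta\leq1/4$, so that $\cosh(\sqrt8\eta)\leq1+5\eta^2$. If $\Gamma(R)\geq2^{-1/(5\eta^2)}$, we obtain $\Gamma(R)\leq2\sqrt{\Gamma(R-D)\Gamma(R+D)}$. Hence, in all cases,
\begin{equation}
\Gamma(R)\leq4\,\Gamma(R-D)+\tfrac14\,\Gamma(R+D)+2^{-1/(5\eta^2)}. \label{linear}
\end{equation}
As in \citet{CR12}, this linear inequality between three input distributions can be summed over the transcripts.

\subsection{Approximate simulation}
We take $\mu(0)=\nu(0)=2/3$, and $\mu(a)=1/(3r)$, $\nu(b)=1/(3s)$ for $a,b\geq1$. For $t\in[0,1]^{r\times s}$, let $\pi_t$ be the table with these margins such that
\[
\pi_t(a,b)=\frac{t_{ab}}{9rs},\qquad a,b\geq1.
\]
Its other entries are positive, and $\pi_t$ is affine in $t$.

Let $\varphi$ and $\varphi'$ have variance one under $\mu$ and $\nu$. After adding constants, both vanish at $0$. Then $1\geq(\frac13-\frac19)\frac1r\sum_a\varphi(a)^2$, so $\sum_a\varphi(a)^2\leq9r/2$. Similarly, $\sum_b\varphi'(b)^2\leq9s/2$. Their covariance under $\pi_t$ is
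\[
\frac1{9rs}\sum_{a,b\geq1}(t_{ab}-1)\varphi(a)\varphi'(b).
\]
The Cauchy--Schwarz inequality gives
\begin{equation}
\|R(\pi_t)\|\leq\frac12,\qquad
\|R(\pi_t)-R(\pi_{t'})\|\leq\frac{1}{2\sqrt{rs}}\Big(\sum_{a,b}(t_{ab}-t'_{ab})^2\Big)^{1/2}. \label{norms}
\end{equation}

\begin{proof}[Proof of the lower bounds of Theorem~\ref{main1}]
Let $0<\eps\leq10^{-4}$, $\tau=450\eps$ and $N=\W(\eps)$, which is a finite integer. Fix $\delta\in(0,1)$ and take $d$ as in Proposition~\ref{gauss}. Consider a protocol of error $\eps$ with at most $N$ bits for the maximally entangled state of dimension $d$. Let $q_t$ be its output law when the inputs follow the latent label model with table $\pi_t$. Since $\E_{\pi_t}p=\pi_t$, the errors $e_t(a,b)=|q_t(a,b)-\pi_t(a,b)|$ have sum at most $2\eps$.

Fix $t$ and a cell $(a,b)$ with $a,b\geq1$. For $j\in\{0,1,2\}$, let $t^j$ be obtained from $t$ by replacing $t_{ab}$ with $j\tau$. By \eqref{norms}, inequality \eqref{linear} applies to the three matrices $I_d\otimes R(\pi_{t^j})$ with $\eta=\tau/(2\sqrt{rs})$. Proposition~\ref{gauss} transfers it to each product \eqref{product}, with a loss of at most $6\delta$. We sum over the transcripts and average over the shared randomness to get
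\[
q_{t^1}(a,b)-4q_{t^0}(a,b)-\tfrac14q_{t^2}(a,b)\leq\gamma,
\qquad\gamma=2^N\big(2^{-4rs/(5\tau^2)}+6\delta\big).
\]
With $\pi$ in place of $q$, the left-hand side equals $\tau/(18rs)$. Therefore,
\[
\frac{\tau}{18rs}\leq4\sum_{j=0}^2e_{t^j}(a,b)+\gamma.
\]
Now draw $t$ uniformly in $\{0,\tau,2\tau\}^{r\times s}$. The sum over $j$ has expectation $3\,\E\,e_t(a,b)$. Summing over the $rs$ cells gives $25\eps=\tau/18\leq24\eps+rs\gamma$. Since $\delta$ is arbitrary and $N$ does not depend on it,
\[
\W(\eps)\geq\frac{4}{5\cdot450^2}\,\frac{rs}{\eps^2}-\log_2\frac{rs}{\eps}\geq3\cdot10^{-6}\,\frac{rs}{\eps^2}.
\]
The last step uses $\log_2z\leq3\cdot10^{-7}z$ for $z=rs/\eps^2\geq10^8$. Finally, $rs\geq m_Am_B/4$, and \eqref{markov} gives $\M(\eps)\geq\eps\W(2\eps)$.
\end{proof}

\subsection{Exact simulation}
For a bound which is linear in $d$, the additive error must be exponentially small. The next proposition, proved in Appendix~\ref{appC}, has this accuracy.

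\begin{prop}[Orthogonal subspaces]\label{orth}
Let $k\geq1$ and $d\geq11k$. Let $P$ and $Q$ be the projections onto the spans of the first $k$ and of the next $k$ columns of a Haar matrix of $SO(d)$. For all $[0,1]$-valued functions $f$ and $g$,
\[
\E[f(P)g(Q)]\geq\big(\E f(P)\,\E g(Q)\big)^2-2^{-k}.
\]
\end{prop}

\begin{proof}[Proof of the lower bound of Theorem~\ref{main2}]
Let $k=\lfloor d/11\rfloor$ and $N=\lfloor k/4\rfloor$. The inputs are $(A_0,A_1)=(I-P,P)$ and $(B_0,B_1)=(I-Q,Q)$, where $P$ and $Q$ are real projections of rank $k$. Any further outcome receives the zero matrix.

Fix the shared randomness. For a transcript $\omega$ of length at most $N$, consider the event that $\omega$ occurs with output $(1,1)$. Let $\alpha_\omega$ be its probability when $P$ and $Q$ are independent and uniform, and let $\beta_\omega$ be its probability when they are drawn as in Proposition~\ref{orth}. By \eqref{product}, $\alpha_\omega^2\leq\beta_\omega+2^{-k}$. Thus,
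\[
\sum_\omega\alpha_\omega\leq\Big(2^N\sum_\omega\beta_\omega+2^{2N-k}\Big)^{1/2}.
\]
When $PQ=0$, the target probability of $(1,1)$ is zero. So $\sum_\omega\beta_\omega$ has mean at most $\eps\leq2^{-d}$ over the shared randomness. By Jensen's inequality, the mean of $\sum_\omega\alpha_\omega$ is at most $(2^{N-d}+2^{2N-k})^{1/2}$, which tends to zero as $d\to\infty$.

For independent inputs, \eqref{trace} shows that the protocol outputs $(1,1)$ with probability at least $(k/d)^2-\eps$. It therefore uses more than $N$ bits with probability at least $1/121-o(1)$, and its mean cost is at least $(1/5324-o(1))\,d$.
\end{proof}

\section{Conclusion and future extensions}\label{conclusion}
The dimension-free cost of simulating local measurements has been determined up to absolute constants, for all numbers of outcomes, both in the worst case and on average. For exact simulation with two outcomes, asking for the correct margins raises the cost from two bits to order $d$, even on average.

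Some questions remain open. We have not optimized the dimension required by Proposition~\ref{gauss}, so the full trade-off between $d$, $\eps$ and the numbers of outcomes is not determined here. In particular, the two bounds of Theorem~\ref{main2} differ by a logarithm of the number of outcomes. Finally, both protocols are interactive, and we do not know whether a single message can achieve the same mean costs.

\appendix
\section{Proof of the Gaussian representation}\label{appA}
Two auxiliary propositions are needed. The first is a quantitative form of the spherical harmonics argument of \citet{Gle57}. The second deduces that every bounded function of a measurement has small influences in a random basis. We then apply the smoothing and replacement method of \citet{MOO10} and \citet{Mos10}.

\begin{prop}[Approximate frame functions]\label{frame}
Let $\varphi$ be an even measurable map from the unit sphere of $\R^3$ to the unit ball of a Euclidean space $H$, and let $z\in H$. If $(u_1,u_2,u_3)$ is a uniform orthonormal basis, then
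\[
\E\|\varphi(u_1)\|^4\leq C\,\E\big[\|\varphi(u_1)\|^2\|\varphi(u_2)\|^2\big]
+C\,\E\Big\|\sum_{i=1}^3\varphi(u_i)-z\Big\|^2,
\]
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Denote the last expectation by $v$. Expand $\varphi=\sum_{\ell\text{ even}}\varphi_\ell$ in spherical harmonics, and put $\varphi^-=\varphi_0+\varphi_2$ and $\varphi^+=\varphi-\varphi^-$. Averaging over the circle orthogonal to a point multiplies $\varphi_\ell$ by the Legendre value $L_\ell(0)=(-1)^{\ell/2}(\ell-1)!!/\ell!!$. For $\ell=2,4,6,\ldots$, these values are $-1/2,3/8,-5/16,\ldots$, with decreasing absolute values. Since $v$ is at least the variance of $\sum_i\varphi(u_i)$,
\begin{equation}
v\geq3\sum_{\ell\geq2}\big(1+2L_\ell(0)\big)\E\|\varphi_\ell\|^2\geq\tfrac98\,\E\|\varphi^+\|^2. \label{gap}
\end{equation}
The harmonics of degrees $0$ and $2$ have an orthonormal basis $Y_1,\ldots,Y_6$ with $\sum_jY_j^2=6$. Hence $\|\varphi^-\|\leq\sqrt6$ and $\|\varphi^+\|\leq1+\sqrt6$ at every point.

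The function $w=\|\varphi^-\|^2$ is a nonnegative polynomial of degree at most four on the sphere. Such polynomials satisfy $\E w^2\leq C\,\E[w(u_1)w(u_2)]$. Indeed, those with $\E w^2=1$ form a compact set, and each of them is positive almost everywhere. The pointwise bounds also give
\begin{align*}
\|\varphi\|^4&\leq C\big(w^2+\|\varphi^+\|^2\big),\\
w(u_1)w(u_2)&\leq4\|\varphi(u_1)\|^2\|\varphi(u_2)\|^2+C\big(\|\varphi^+(u_1)\|^2+\|\varphi^+(u_2)\|^2\big).
\end{align*}
Taking expectations and using \eqref{gap} ends the proof.
\end{proof}

For $F\in L^2(\mu^{\otimes d})$, let $F=\sum_SF_S$ be the Hoeffding decomposition: $F_S$ depends only on $(x_i)_{i\in S}$ and is centred in each of these variables. For $\rho\in(0,1)$, let
\[
T_\rho F=\sum_S\rho^{|S|}F_S,\qquad I_i(F)=\sum_{S\ni i}\rho^{2|S|}\|F_S\|_2^2.
\]
The operator $T_\rho$ averages over independent resampling of each coordinate with probability $1-\rho$, so it preserves the range $[0,1]$.

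\begin{prop}[Small influences]\label{influence}
Let $f$ take values in $[0,1]$, and let $F^U(x)=f(A(U,x))$. For $d\geq3$,
\[
\E_U\sum_{i=1}^dI_i(F^U)^2\leq C/d,
\]
where $C$ depends only on $\mu$ and $\rho$.
\end{prop}

\begin{proof}
In this proof, the constants depend only on $\mu$ and $\rho$. Write $I_i=I_i(F^U)$ and
\[
J=\sum_{S:\,|S\cap\{1,2,3\}|\geq2}\rho^{2|S|}\|F^U_S\|_2^2.
\]
We have $I_i\leq1$, $J\leq1$ and $\sum_iI_i\leq\sup_nn\rho^{2n}\leq C$. The law of $U$ is invariant under permutations of its columns. Moreover, among the sets of size $n$, a proportion of at most $3n^2/(d(d-1))$ contain two elements of $\{1,2,3\}$. It follows that
\begin{equation}
\E_U[I_1I_2]\leq C/d^2,\qquad\E_UJ\leq C/d^2. \label{pairs}
\end{equation}

Condition on $u_4,\ldots,u_d$. Then $(u_1,u_2,u_3)$ is a uniform orthonormal basis of a fixed three-dimensional space $V$. Let $H=L^2(\mu^{\otimes(d-3)})$. Let $\Psi(x_1,x_2,x_3)\in H$ be obtained from $F^U(x_1,x_2,x_3,\cdot)$ by applying $T_\rho$ to the last $d-3$ variables. It depends on the first three vectors and their labels only through the projections $\sum_{i\leq3:\,x_i=a}u_iu_i^\top$.

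Fix $a\geq1$. For a unit vector $u\in V$, take the value of $\Psi$ when the line $\R u$ has label $a$ and $V\cap u^\perp$ has label $0$, and subtract $\Psi(0,0,0)$. This defines an even map $\varphi_a$ with $\|\varphi_a(u)\|\leq1$. Neither this map nor $z_a=\Psi(a,a,a)-\Psi(0,0,0)$ depends on the basis of $V$.

For a given basis, the Hoeffding decomposition in $(x_1,x_2,x_3)$ reads
\[
\Psi=\Psi_\emptyset+\Psi_1(x_1)+\Psi_2(x_2)+\Psi_3(x_3)+\Psi',
\]
where $\Psi'$ collects the interactions. By orthogonality,
\[
\E_x\|\Psi'\|^2\leq\rho^{-6}J,\qquad
\rho^2\,\E_x\|\Psi_i\|^2\leq I_i\leq\E_x\|\Psi_i\|^2+J\quad(i\leq3).
\]
Since $\mu$ is positive on a finite set, $\|\Psi'\|^2\leq CJ$ for every triple of labels. Thus, $\varphi_a(u_i)$ is within $C\sqrt J$ of $\Psi_i(a)-\Psi_i(0)$, and $z_a$ is within $C\sqrt J$ of the sum of these three differences. As $\Psi_i$ is centred, $\E_x\|\Psi_i\|^2$ is within constant factors of $\sum_a\|\Psi_i(a)-\Psi_i(0)\|^2$. We obtain
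\begin{gather}
\|\varphi_a(u_i)\|^2\leq C(I_i+J),\qquad\Big\|\sum_{i=1}^3\varphi_a(u_i)-z_a\Big\|^2\leq CJ,\label{first}\\
I_1\leq C\Big(J+\sum_{a\geq1}\|\varphi_a(u_1)\|^2\Big).\label{second}
\end{gather}
Apply Proposition~\ref{frame} to $\varphi_a$ and $z_a$, then remove the conditioning. By \eqref{first} and \eqref{pairs},
\[
\E_U\|\varphi_a(u_1)\|^4\leq C\,\E_U\big[(I_1+J)(I_2+J)+J\big]\leq C/d^2.
\]
Now \eqref{second} gives $\E_UI_1^2\leq C/d^2$. The result follows because all the $I_i$ have the same law.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gauss}]
Put $\delta'=\delta/6$ and $\rho=1-\delta'$, and choose an integer $K$ with $\rho^K\leq\delta'$. Let $\xi:\R\to[0,1]$ be smooth and $1$-Lipschitz, with bounded derivatives, and such that $|\xi(t)-t|\leq\delta'$ on $[0,1]$. Fix $U$, and let $F(x)=f(A(U,x))$ and $G(y)=g(B(U,y))$.

\emph{Smoothing.} Under $\pi^{\otimes d}$, we have $\E[F_SG_{S'}]=0$ for $S\neq S'$. In the tensor bases built from $\chi$ and $\chi'$, the bilinear form $\E[F_SG_S]$ has matrix $R(\pi)^{\otimes|S|}$, whose norm is at most $2^{-|S|}$. Hence,
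\[
\big|\E[FG]-\E[T_\rho F\,T_\rho G]\big|\leq\sup_n2^{-n}(1-\rho^{2n})\leq\delta'.
\]
Let $F^*=\sum_{|S|\leq K}\rho^{|S|}F_S$, and define $G^*$ likewise. We have $\|\xi(F^*)-T_\rho F\|_2\leq2\delta'$, and the same holds for $G$. So,
\begin{equation}
\big|\E[FG]-\E[\xi(F^*)\xi(G^*)]\big|\leq5\delta'. \label{smooth}
\end{equation}
The function $F^*$ is a polynomial of degree at most $K$ in the blocks $\chi(x_1),\ldots,\chi(x_d)$, and it is affine in each block. We regard it as a polynomial on $\R^{dr}$ and set $\tilde f_U=\xi\circ F^*$. Similarly, $\tilde g_U=\xi\circ G^*$. These functions depend on $\pi$ only through its margins.

\emph{Replacement.} For $i=1,\ldots,d$ in turn, replace $(\chi(x_i),\chi'(y_i))$ by an independent centred Gaussian vector with the same covariance. At step $i$, write $F^*=F_0+F_1$ and $G^*=G_0+G_1$, where $F_0$ and $G_0$ do not involve block $i$, and $F_1$ and $G_1$ are linear in it. Expand $\xi(F_0+F_1)\xi(G_0+G_1)$ to second order in $(F_1,G_1)$. The expectation of the Taylor polynomial is unchanged by the replacement, and the remainder is at most $C(|F_1|^3+|G_1|^3)$.

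Before and after the replacement, orthonormality gives $\E F_1^2\leq I_i(F)$. We use hypercontractivity in the following form \citep[Section~3]{MOO10}. Consider independent blocks, each either standard Gaussian or distributed as $\chi(x_1)$. A polynomial of degree at most $K$ which is affine in each block then satisfies $\|\cdot\|_3\leq C(K,\mu)\|\cdot\|_2$. Thus $\E|F_1|^3\leq CI_i(F)^{3/2}$, and likewise for $G_1$. Summing over the steps gives
\[
\Big|\E[\xi(F^*)\xi(G^*)]-\Gamma_{\tilde f_U,\tilde g_U}\big(I_d\otimes R(\pi)\big)\Big|
\leq C\sum_i\big(I_i(F)^{3/2}+I_i(G)^{3/2}\big),
\]
where the first expectation is under $\pi^{\otimes d}$ and $C$ depends only on $\mu,\nu,\delta$. We have $\sum_iI_i^{3/2}\leq(\sum_iI_i)^{1/2}(\sum_iI_i^2)^{1/2}$ and $\sum_iI_i\leq C$. By Proposition~\ref{influence}, the mean of the right-hand side over $U$ is at most $C/\sqrt d$. This is less than $\delta'$ for large $d$, and \eqref{smooth} completes the proof.
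\end{proof}

\section{Proof of the three-point inequality}\label{appB}
We bound the second derivative of $\log\Gamma$, first at independence and then at a general matrix, and we integrate this bound. By mollification and dominated convergence, we may assume that $f$ and $g$ are smooth, have bounded derivatives and are bounded below by a positive constant.

\subsection{Second derivative at independence}
Let $q(t)=\Gamma(tD)$. Reweight the standard Gaussian law by $f/\E f$, and denote the resulting mean and covariance by $v$ and $I+S$. Define $w$ and $I+T$ from $g$ in the same way. Gaussian integration by parts gives
\[
q'(t)=\E\big[\nabla f(X)^\top D\,\nabla g(Y)\big],\qquad
q''(t)=\E\tr\big(\nabla^2f(X)\,D\,\nabla^2g(Y)\,D^\top\big).
\]
It also gives $\E\nabla f=v\,\E f$ and $\E\nabla^2f=(S+vv^\top)\,\E f$, and similarly for $g$. Therefore,
\begin{equation}
(\log q)''(0)=\tr(SDTD^\top)+v^\top DTD^\top v+w^\top D^\top SDw. \label{hessian}
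\end{equation}
Since $S\succ-I$ and $T\succ-I$, the sum of the last two terms is at least $-\|D\|^2(\|v\|^2+\|w\|^2)$.

Let $\psi(\lambda)=\lambda-\log(1+\lambda)\geq0$. For $\lambda,\lambda'>-1$,
\[
\psi(\lambda)+\psi(\lambda')+\lambda\lambda'=\psi\big((1+\lambda)(1+\lambda')-1\big)\geq0.
\]
Write $D$ in orthonormal eigenbases of $S$ and $T$, whose eigenvalues are $\lambda_i$ and $\lambda'_j$. The row and column sums of $(D_{ij}^2)$ are at most $\|D\|^2$, so
\[
\tr(SDTD^\top)=\sum_{i,j}\lambda_i\lambda'_jD_{ij}^2\geq-\|D\|^2\Big(\sum_i\psi(\lambda_i)+\sum_j\psi(\lambda'_j)\Big).
\]
As $f\leq1$, the Kullback--Leibler divergence of the reweighted law from the standard Gaussian law is at most $\log(1/\E f)$. For a given mean and covariance, this divergence is smallest for the Gaussian law. Hence $\|v\|^2+\sum_i\psi(\lambda_i)\leq2\log(1/\E f)$, and similarly for $g$. With \eqref{hessian}, we obtain
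\begin{equation}
(\log q)''(0)\geq-2\|D\|^2\log\big(1/q(0)\big). \label{indep}
\end{equation}

\subsection{Second derivative at a general matrix}
Let $\|R'\|\leq1/2$, and now let $q(t)=\Gamma(R'+tD)$. There is a centred Gaussian vector $Z=(Z_1,Z_2)$ whose two parts have covariance $I/2$ and cross-covariance $R'$. For small $t$, we can write $(X,Y)=Z+2^{-1/2}(X',Y')$, where $(X',Y')$ is independent of $Z$, has standard margins and has cross-covariance $2tD$. Thus $q(t)=\E q_Z(t)$, where $q_Z(t)=\E[f(X)g(Y)\mid Z]$. Each $q_Z$ satisfies \eqref{indep} with $2D$ in place of $D$. At $t=0$, this gives
\[
q''\geq\E\frac{(q_Z')^2}{q_Z}-8\eta^2\,\E\Big[q_Z\log\frac1{q_Z}\Big]
\geq\frac{(q')^2}{q}-8\eta^2q\log\frac1q,
\]
by the inequalities of Cauchy--Schwarz and Jensen.

\subsection{Integration}
The last bound applies to every $R'$ between $R-D$ and $R+D$. So $L(t)=-\log\Gamma(R+tD)$ satisfies $L''\leq\kappa^2L$ on $[-1,1]$, with $\kappa=\sqrt8\eta$. The even function $\ell(t)=L(t)+L(-t)$ satisfies the same inequality. Hence $\ell'(t)\cosh(\kappa t)-\kappa\ell(t)\sinh(\kappa t)$ is nonincreasing, and it vanishes at $0$. It follows that $\ell(t)/\cosh(\kappa t)$ is nonincreasing on $[0,1]$. We conclude that $L(1)+L(-1)\leq2\cosh(\kappa)L(0)$, which is Proposition~\ref{three}. \qed

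\section{Proof of the inequality for orthogonal subspaces}\label{appC}
We use heat-flow monotonicity, as developed for Brascamp--Lieb inequalities by \citet{CLL04} and \citet{BCLM11}. The reverse inequality needed here holds because a truncation keeps the gradients from concentrating on the directions which move both subspaces.

Let $\beta=2^{-k/2}$, $F_0=\max(f(P),\beta)$ and $G_0=\max(g(Q),\beta)$, regarded as functions of $U=(u_1,\ldots,u_d)\in SO(d)$. At every point, $F_0^2G_0^2\leq f(P)g(Q)+\beta^2$. So it is enough to prove that
\begin{equation}
\E[F_0^2G_0^2]\geq(\E F_0\,\E G_0)^2. \label{goal}
\end{equation}

For $i<j$, let $\partial_{ij}$ be the derivative along the rotation of the columns $u_i$ and $u_j$ in their plane, and let $\nabla=(\partial_{ij})_{i<j}$. The Laplacian $\Delta=\sum_{i<j}\partial_{ij}^2$ commutes with left and right translations. Hence, for $t>0$, $F=e^{t\Delta}F_0$ is a smooth function of $P$ alone and $G=e^{t\Delta}G_0$ is a smooth function of $Q$ alone. Both take values in $[\beta,1]$. Let $\nabla'$ collect the derivatives $\partial_{ij}$ with $i\leq k<j\leq2k$. These are the only rotations which move both $P$ and $Q$. Integration by parts gives
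\begin{align}
\frac{d}{dt}\E[F^2G^2]
&=-2\,\E\big[G^2\|\nabla F\|^2+F^2\|\nabla G\|^2+4FG\langle\nabla'F,\nabla'G\rangle\big]\notag\\
&\leq-2\,\E\big[G^2(\|\nabla F\|^2-2\|\nabla'F\|^2)+F^2(\|\nabla G\|^2-2\|\nabla'G\|^2)\big].\label{flow}
\end{align}

Condition on $P$. The gradient of $F$ on the Grassmannian is a linear map $M_P$ from the range of $P$ to its kernel, with $\partial_{ij}F=\langle M_Pu_i,u_j\rangle$ for $i\leq k<j$. Let $s_l$ be its singular values and let $v_l\in\ker P$ be its left singular vectors. Then
\begin{equation}
\|\nabla F\|^2=\sum_ls_l^2,\qquad\|\nabla'F\|^2=\sum_ls_l^2\|Qv_l\|^2. \label{singular}
\end{equation}
Given $P$, the range of $Q$ is a uniform $k$-dimensional subspace of $\ker P$. For a unit vector $v\in\ker P$, the variable $\|Qv\|^2$ thus has the beta distribution with parameters $k/2$ and $(d-2k)/2$. Since $d\geq11k$,
\[
\E\big[\|Qv\|^{2k}\mid P\big]=\prod_{l=0}^{k-1}\frac{k+2l}{d-k+2l}\leq\Big(\frac{3k}{d+k}\Big)^k\leq4^{-k}.
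\]
Reweight the conditional law of $Q$ by the density $G^2/\E[G^2\mid P]$, which is at most $\beta^{-2}=2^k$. Jensen's inequality under the reweighted law gives
\[
\frac{\E[G^2\|Qv\|^2\mid P]}{\E[G^2\mid P]}\leq(2^k4^{-k})^{1/k}=\frac12.
\]
By \eqref{singular}, we obtain $2\,\E[G^2\|\nabla'F\|^2]\leq\E[G^2\|\nabla F\|^2]$. The same inequality holds with $F$ and $G$ exchanged.

So \eqref{flow} shows that $\E[F^2G^2]$ is nonincreasing in $t$. It tends to $\E[F_0^2G_0^2]$ as $t\to0$. Since $SO(d)$ is compact and connected, it tends to $(\E F_0\,\E G_0)^2$ as $t\to\infty$. This proves \eqref{goal}, and hence Proposition~\ref{orth}. \qed

\end{document}
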